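\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Acal}{\mathcal A}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\Gbar}{\overline{\mathcal G}}
\newcommand{\Ical}{\mathcal I}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Ncal}{\mathcal N}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Xcal}{\mathcal X}
\newcommand{\FF}{\mathbb F}
\newcommand{\GG}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Kbar}{\bar K}
\newcommand{\Fbar}{\bar F}
\newcommand{\hhat}{\hat h}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[Small Specializations in Positive Characteristic]
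{The Relative Bogomolov Conjecture for Curves over Global Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a global field of characteristic $p>0$, let $\Acal\to C$ be an abelian scheme of relative dimension $g\ge2$ over a curve defined over $\Kbar$, and let $P$ be a section whose multiples are Zariski dense. We prove that, unless $(\Acal,P)$ comes from a curve over a finite field, there is an $\epsilon>0$ such that
\[
\hhat\bigl(P(t)\bigr)\ge\epsilon
\]
for all but finitely many $t\in C(\Kbar)$. This is the characteristic $p$ form of a conjecture of Zhang, and it contains the relative Manin--Mumford conjecture for curves over $K$. No assumption is made on the $p$-rank, the endomorphisms, or the reduction of $\Acal$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Acal\to C$ be an abelian scheme over a curve defined over a number field, with geometrically simple generic fiber of dimension at least $2$, and let $P$ be a non-torsion section. Zhang \cite{ZhangICM} conjectured that for some $\epsilon>0$, the set
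\[
\bigl\{t\in C(\bar\QQ):\hhat\bigl(P(t)\bigr)<\epsilon\bigr\}
\]
is finite. If simplicity is replaced by the requirement that the multiples of $P$ be Zariski dense, one obtains the case of curves in the relative Bogomolov conjecture of Dimitrov, Gao and Habegger \cite{DGH}. Section~\ref{sec:survey} describes what is known.

In this paper we prove the corresponding statement over global fields of positive characteristic, in every relative dimension. There is one new exception. A section that is defined over a finite field is torsion at every point of its base over $\bar\FF_p$, so such sections must be set aside.

\begin{definition}\label{def:finitefield}
Let $K$ be a global field of characteristic $p$, let $C/\Kbar$ be a curve, and let $P$ be a section of an abelian scheme $\Acal\to C$. We say that $(\Acal,P)$ \emph{comes from a finite field} if there are an abelian scheme $\Acal_1\to C_1$ over a curve $C_1/\bar\FF_p$, a section $P_1$ of $\Acal_1$, and non-constant maps $C'\to C$ and $C'\to C_1\otimes\Kbar$ from a curve $C'/\Kbar$, such that over $C'$ some isogeny $\Acal_1\to\Acal$ carries $P_1$ to a non-zero multiple of $P$.
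\end{definition}

\begin{theorem}\label{thm:main}
Fix the following data\textup:
\begin{itemize}
\item[$K$] a global field of characteristic $p>0$.
\item[$C$] a smooth irreducible curve over $\Kbar$.
\item[$\Acal$] an abelian scheme over $C$ of relative dimension $g\ge2$.
\item[$\hhat$] the fiberwise canonical height for a symmetric, relatively ample line bundle on $\Acal$.
\item[$P$] a section whose multiples are Zariski dense in $\Acal$.
\end{itemize}
Then the following are equivalent.
\begin{itemize}
\item[(a)] The pair $(\Acal,P)$ does not come from a finite field.
\item[(b)] There are only finitely many $t\in C(\Kbar)$ for which $P(t)$ is torsion.
\item[(c)] There is an $\epsilon>0$ such that only finitely many $t\in C(\Kbar)$ satisfy $\hhat\bigl(P(t)\bigr)<\epsilon$.
\end{itemize}
\end{theorem}

The substance is that (a) implies (c). A curve over $K$ spreads out to a surface over $\bar\FF_p$, and we deduce this implication from a height inequality for the curves on that surface (Theorem~\ref{thm:surface}).

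\begin{remark}
If the generic fiber is geometrically simple, then every non-torsion section has dense multiples, so Theorem~\ref{thm:main} covers Zhang's formulation. An arbitrary section has a multiple that is dense in an abelian subscheme, and the theorem applies if that subscheme has relative dimension at least $2$. In relative dimension $1$, being torsion is a condition of codimension one, and no finiteness is expected.
\end{remark}

\begin{remark}
The proof has three steps. Suppose that there are infinitely many specializations whose heights tend to $0$. First, we use the inseparability of multiplication by $p$ to show that \emph{every} closed point of the surface at which $P$ extends lies on a curve along which $P$ is torsion (Proposition~\ref{prop:torsioncurve}). Second, we use these curves to find a place of bad reduction at which a multiple of $P$ lies exactly in a one-dimensional subtorus of the uniformization (Proposition~\ref{prop:subtorus}). Third, we expand theta functions in Fourier series along that subtorus. The decay of the coefficients makes a determinant too small for the product formula (Proposition~\ref{prop:fourier}). The assumption $g\ge2$ is used in the first and third steps.
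\end{remark}

\begin{remark}
We do not treat subvarieties of dimension greater than one, and we do not obtain Zhang's conjecture over number fields. The first step needs $p^rP$ to meet the zero section to order $p^r$ in both directions of the surface. On an arithmetic surface this fails in the $p$-adic direction.
\end{remark}

\section{Survey of Earlier Results and Methods}\label{sec:survey}

In characteristic $0$, the finiteness of torsion specializations was proven for the square of the Legendre family in \cite[Masser--Zannier (2010)]{MZ1}, for simple abelian surfaces in \cite[Masser--Zannier (2015)]{MZ2}, and for curves in arbitrary abelian schemes in \cite[Masser--Zannier (2020)]{MZ3}. Subvarieties of any dimension are treated in \cite[Gao--Habegger (2023)]{GH}. These proofs count rational points in the Betti coordinates. That method does not apply to non-torsion points of small height, and it is not available in characteristic $p$.

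For points of small height over number fields, the case of a curve in a product of elliptic surfaces was settled in \cite[DeMarco--Mavraki (2020)]{DM}, and subvarieties of fibered products of elliptic curves were handled in \cite[K\"uhne (2024)]{Kuhne}. These are the closest predecessors of Theorem~\ref{thm:main}. Both papers compare the equidistribution measures attached to different elliptic factors, so they do not reach simple abelian varieties.

In characteristic $p$, the Manin--Mumford conjecture for a single abelian variety was proven in \cite[Pink--Roessler (2004)]{PR} and \cite[Scanlon (2005)]{Scanlon}, and the geometric Bogomolov conjecture in \cite[Xie--Yuan (2022)]{XY}. Height gaps that are uniform in the abelian variety appear in \cite[Lin--Lu--Yap (2026)]{LLY}. These results concern points lying on a positive-dimensional subvariety of one fiber, whereas a section meets each fiber once. We know of no published proof of either (b) or (c) of Theorem~\ref{thm:main} for general families.

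Several of our tools are classical. Lemma~\ref{lem:intersections}(a) is the geometric form of Zhang's inequality for the essential minimum \cite{ZhangJAMS}. The use of Frobenius to increase the vanishing of an auxiliary function goes back to \cite[Dobrowolski (1979)]{Dob}. The final step is an interpolation determinant in the sense of \cite[Laurent (1994)]{Laurent}, combined with a zero estimate of the type in \cite[Masser--W\"ustholz (1981)]{MW}. Estimates for sections of high degree at places of bad reduction have been used to bound small points in a single abelian variety in \cite{Looper,LY,GG}.

\section{An Overview of Models and Canonical Heights}\label{sec:models}

We set the following notation:
\begin{itemize}
\item[$k$] the field $\bar\FF_p$.
\item[$F$] a finitely generated extension of $k$ of transcendence degree $2$.
\item[$A$] an abelian variety of dimension $g$ over $F$.
\item[$\Lcal$] a symmetric ample line bundle on $A$, rigidified at $0$.
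\item[$P$] a point of $A(F)$ whose multiples are Zariski dense in $A$.
\item[$\ell$] a prime different from $p$.
\end{itemize}
Every non-zero multiple of $P$ also has dense multiples. We may replace $F$ by a finite extension and $\Lcal$ by a power. So we assume that $A[\ell]\subset A(F)$. We also assume that if $A_{\Fbar}$ maps onto a non-zero abelian variety defined over $k$, then one such map is defined over $F$.

\begin{definition}
A \emph{model} consists of a smooth projective surface $S/k$ with function field $F$, a semiabelian scheme $\pi:\Gcal\to S$ with generic fiber $A$, and a dense open set $U\subset S$, subject to three conditions:
\begin{itemize}
\item[(1)] The \emph{boundary} $S\smallsetminus U$ is a simple normal crossings divisor.
\item[(2)] $\Gcal_U$ is an abelian scheme, and $\Lcal$ extends to a symmetric rigidified relatively ample line bundle on it.
\item[(3)] The set $W$ of non-zero $p$-torsion points of $\Gcal_U$ is closed in $\Gcal_U$.
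\end{itemize}
\end{definition}

Gabber's lemma \cite{Deligne} says that an abelian scheme over a dense open subset of a proper variety extends to a semiabelian scheme after an alteration. Condition (3) holds after shrinking $U$, since every component of $\Gcal_U[p]$ dominates $U$. Hence, by resolution of singularities for surfaces, models exist after a finite extension of $F$, and they can be chosen to dominate any given projective surface whose function field lies in $F$. Blowing up a boundary point produces another model.

Fix a model and a very ample divisor $H$ on $S$. A power of $\Lcal$ extends to a relatively ample line bundle on $\Gcal$ \cite[XI.1.13]{Raynaud}. So we may embed $\Gcal$ as a dense open subset of a projective variety $\pi:\Gbar\to S$ carrying a very ample divisor $D$ such that
\[
D-\pi^*H\text{ is nef}\qquad\text{and}\qquad \Ocal(D-\pi^*D_0)|_{\Gcal_U}\cong\Lcal,
\]
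where $D_0$ is the pull-back of $D$ by the zero section. For $n\ge1$, the rational map $nP:S\dashrightarrow\Gbar$ becomes a morphism after blowing up its points of indeterminacy, and we put
\[
D_n=(nP)^*D.
\]
This divisor class is base point free, hence nef. We compute intersection numbers on a common blow-up of $S$, pulling back divisor classes and taking strict transforms of curves.

A \emph{test curve} is a regular integral projective curve $Y$ over a field $k'\supset k$, together with a $k$-morphism $Y\to S$ that sends the generic point into $U$. The field $k'(Y)$ has a product formula. We write $\hhat_Y(P)$ for the canonical height of the resulting point relative to $\Lcal$, without dividing by any degree. For an irreducible curve $T\subset S$ that meets $U$, we define $\hhat_T(P)$ using the normalization of $T$.

At each place $v$, the bundle $\Lcal$ has a canonical metric $\|\cdot\|_v$, and for a section $\sigma$ we let $\|\sigma\|_v$ denote the supremum norm. Sums over the places of a finite extension of $k'(Y)$ carry the usual weights, so that they do not depend on the extension.

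\begin{lemma}[Silverman--Tate \cite{Silverman}]\label{lem:ST}
There are a constant $c_1$ and a non-zero section $\theta\in H^0(A,\Lcal)$ such that every test curve $Y$ has the following properties.
\begin{itemize}
\item[(a)] $\bigl|\deg_Y(nP)^*D-n^2\hhat_Y(P)\bigr|\le c_1\deg_YH$ for all $n\ge1$.
\item[(b)] If $Y\to S$ is dominant, then $\sum_v\log\|\theta\|_v\le c_1\deg_YH$.
\end{itemize}
\end{lemma}
\begin{proof}
See Appendix~\ref{app:ST}.
\end{proof}

We use two global theorems.

\begin{theorem}[Lang--N\'eron; see {\cite[\S9]{Conrad}}]\label{thm:LN}
Let $F_1$ be the function field of a curve over an algebraically closed field $k_1$, let $B/F_1$ be an abelian variety, and let $B_1\to B$ be its $F_1/k_1$-trace, which has finite kernel. Every point of $B(F_1)$ of canonical height $0$ has a non-zero multiple in the image of $B_1(k_1)$.
\end{theorem}

\begin{theorem}[Hrushovski \cite{Hrushovski}]\label{thm:ML}
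Suppose that $A_{\Fbar}$ has no non-zero quotient defined over $k$. Then the Zariski closure of any subset of a finitely generated subgroup of $A(\Fbar)$ is a finite union of translates of abelian subvarieties.
\end{theorem}

\section{Intersection Numbers and Curves of Small Height}

\begin{definition}
The pair $(A,P)$ \emph{descends} if there are an algebraically closed field $k_1\subset\Fbar$ of transcendence degree $1$ over $k$, an abelian variety $A_1/k_1$, and an isogeny $A_1\otimes\Fbar\to A\otimes\Fbar$ that carries a point of $A_1(k_1)$ to a non-zero multiple of $P$.
\end{definition}

\begin{lemma}\label{lem:descent}
Let $G$ be a divisor on a blow-up of $S$ with $h^0(G)\ge2$. If $D_n\cdot G$ is bounded for $n$ in an infinite set, then $(A,P)$ descends.
\end{lemma}
\begin{proof}
Let $f\in F$ be the ratio of two independent sections of $G$, and blow up so that $f$ is a morphism to $\PP^1$. If $\Phi$ is the class of a fiber, then $G-\Phi$ is effective, so $D_n\cdot\Phi\le D_n\cdot G$. The generic fiber $Y$ of $f$ is a test curve over $k(f)$, and Lemma~\ref{lem:ST}(a) gives $\hhat_Y(P)=0$.

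Let $k_1$ be the algebraic closure of $k(f)$. By Theorem~\ref{thm:LN} over $Fk_1$, a non-zero multiple of $P$ comes from a $k_1$-point of the trace. The multiples of that point are dense in $A$, so the trace map is surjective, and hence is an isogeny.
\end{proof}

From here until the end of the proof of Theorem~\ref{thm:surface}, we make the following assumption, and we work toward a contradiction.
\begin{equation}\label{eqn:standing}
\parbox{0.85\linewidth}{We have $g\ge2$, the pair $(A,P)$ does not descend, and there are distinct irreducible curves $T_1,T_2,\ldots$ in $S$, each meeting $U$, with $\hhat_{T_i}(P)/(H\cdot T_i)\to0$.}
\end{equation}
The last condition passes from any projective surface to a generically finite cover. Indeed, if a curve $T'$ maps onto $T$ with degree $d$, then $\hhat_{T'}(P)=d\,\hhat_T(P)$, while the degree of $T'$ is at least a fixed positive multiple of $d\,(H\cdot T)$. In particular, \eqref{eqn:standing} survives blowing up. Constants implied by $\ll$ may depend on the model and on $P$.

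\begin{lemma}\label{lem:intersections}
Assume \eqref{eqn:standing}.
\begin{itemize}
\item[(a)] Let $G$ be a nef divisor on a blow-up of $S$, and suppose that $\limsup_i(G\cdot T_i)/(H\cdot T_i)\le c$. Then $G^2\le2c\,(G\cdot H)$.
\item[(b)] For all $m,n\ge1$ we have
\[
D_n^2\ll H\cdot D_n\ll n^2\qquad\text{and}\qquad D_m\cdot D_n\ll m^2+n^2.
\]
Further, $H\cdot D_n\to\infty$ as $n\to\infty$.
\item[(c)] For every $m\ge1$, the set $\{p^rmP:r\ge0\}$ is Zariski dense in $A$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Suppose that $G^2>2c'(G\cdot H)$ for a rational number $c'>c$. Then $G-c'H$ has positive self-intersection and positive intersection with $G$, so Riemann--Roch shows that some multiple of it is effective. Hence $G\cdot T_i\ge c'(H\cdot T_i)$ for all but finitely many $i$, contrary to hypothesis.

(b) Lemma~\ref{lem:ST}(a), applied to the generic member $Y$ of $|H|$, gives
\[
H\cdot D_n=n^2\hhat_Y(P)+O(1).
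\]
This is unbounded by Lemma~\ref{lem:descent}, so it tends to infinity. For fixed $n$, Lemma~\ref{lem:ST}(a) and \eqref{eqn:standing} give $\limsup_i(D_n\cdot T_i)/(H\cdot T_i)\le c_1$. The remaining estimates follow by applying (a) to $D_n$ and to $D_m+D_n$.

(c) Suppose first that there is a surjection $\psi:A\to A_0\otimes F$, where $A_0\ne0$ is an abelian variety over $k$. Then $\psi(P)$ is a morphism $S\to A_0$. It is non-constant, since $A_0(k)$ is a torsion group. Let $G$ be the pull-back of a very ample symmetric divisor on $A_0$, so $G$ is nef and $h^0(G)\ge2$. The number $G\cdot T_i$ is the canonical height of $\psi(P)$ on $T_i$, so $G\cdot T_i\ll\hhat_{T_i}(P)$. We may thus apply (a) to $D_n+jG$ with $c=c_1$, for any $j\ge1$, to obtain
\[
2j\,(D_n\cdot G)\le2c_1\bigl(H\cdot D_n+j\,(H\cdot G)\bigr).
\]
Letting $j\to\infty$ gives $D_n\cdot G\le c_1(H\cdot G)$. By Lemma~\ref{lem:descent} this contradicts \eqref{eqn:standing}.

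So Theorem~\ref{thm:ML} applies. One of the translates making up the closure of $\{p^rmP\}$ contains two of these points. The corresponding abelian subvariety contains a non-zero multiple of $P$, and therefore equals $A$.
\end{proof}

\section{Torsion Curves via Frobenius}

\begin{proposition}\label{prop:torsioncurve}
Assume \eqref{eqn:standing}. Let $x\in S(k)$, and suppose that some non-zero multiple of $P$ is a section of $\Gcal$ near $x$. Then some such multiple vanishes along a curve passing through $x$.
\end{proposition}

\begin{proof}
Suppose not. The group $\Gcal_x(k)$ is torsion, so there is an $m\ge1$ such that $Q=mP$ is a section of $\Gcal$ near $x$ and $Q(x)=0$. All blow-ups in this proof are taken to be isomorphisms near $x$. Implied constants may depend on $m$, but not on the parameters $N,\tau,a,j,r$ introduced below.

Let $\Ical$ be the ideal sheaf of the zero section. Multiplication by $p$ on $\Gcal$ factors through the relative Frobenius, so $[p]^*\Ical\subset\Ical^p$. Hence
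\begin{equation}\label{eqn:tangency}
(p^rQ)^*\Ical\subset\mathfrak m_x^{p^r}\quad\text{for all $r\ge0$.}
\end{equation}

\smallskip\noindent\textbf{Step 1: An auxiliary section.}
Let $N,\tau\ge1$. By Lemma~\ref{lem:intersections}(b) we can choose a multiple $a$ of $m$ such that
\[
b:=H\cdot D_a\ge\tau.
\]
Let $S'$ be a blow-up on which $aP$ is a morphism, and put $\Gcal'=\Gcal\times_SS'$. Let $\Xcal$ be the closure of the graph of $[N]:\Gcal'\to\Gcal'$ in $\Gbar\times_S\Gbar\times_SS'$. This is a projective variety of dimension $g+2$ that contains $\Gcal'$ as an open subset. Write $[N]^*D$ for the pull-back of $D$ from the second factor, and consider the nef divisor
\[
\Ncal=[N]^*D+\pi^*D_a.
\]
Since $[N]^*D-\pi^*H$ is also nef, we have
\begin{equation}\label{eqn:volume}
\Ncal^{g+2}\ge\bigl([N]^*D\bigr)^g\cdot\pi^*H\cdot\pi^*D_a\ge N^{2g}b.
\end{equation}
By asymptotic Riemann--Roch, $h^0(j\Ncal)\sim\Ncal^{g+2}j^{g+2}/(g+2)!$ as $j\to\infty$.

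We count the linear conditions for a section of $j\Ncal$ to vanish to order $\tau j$ along the zero section of $\Gcal'$. Let $\omega$ be the conormal bundle of the zero section of $\Gcal$, and fix an injection $\omega\hookrightarrow\Ocal(c_2H)^{\oplus g}$. The restriction of $\Ncal$ to the zero section is $D_0+D_a$. So the number of conditions is at most
\begin{multline*}
\sum_{0\le i<\tau j}h^0\bigl(S',\operatorname{Sym}^i\omega\otimes\Ocal(jD_0+jD_a)\bigr)\\
\le(\tau j)^g\,h^0\bigl(S',j(D_0+D_a+c_2\tau H)\bigr).
\end{multline*}
The divisor $D_0+D_a+c_2\tau H$ is nef. Since $D_a^2\ll b$ and $\tau\le b$, its self-intersection is $O(\tau b)$. For large $j$ there are thus $O(\tau^{g+1}b\,j^{g+2})$ conditions. Comparing with \eqref{eqn:volume}, we find a constant $c_3>0$ with the following property. If $N$ is large and
\begin{equation}\label{eqn:tau}
\tau=\bigl\lfloor c_3N^{2g/(g+1)}\bigr\rfloor,
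\end{equation}
then for some $j\ge1$ there is a non-zero section $\sigma$ of $j\Ncal$ that vanishes to order at least $\tau j$ along the zero section.

\smallskip\noindent\textbf{Step 2: Two curves through $x$.}
By Lemma~\ref{lem:intersections}(c) there is an $r$ with $p^r\ge a$ and $\sigma(p^rQ)\ne0$. Pulling back $\sigma$ by $p^rQ$ gives an effective divisor $\Gamma$ on a blow-up of $S$. Using \eqref{eqn:tangency}, we have
\[
\Gamma\sim j\bigl(D_{Nmp^r}+D_a\bigr)\qquad\text{and}\qquad\operatorname{mult}_x\Gamma\ge\tau jp^r.
\]

Choose $s$ with $Np^r\le p^s<Np^{r+1}$, and fix $c_4$ so that $\Ical(c_4D)$ is globally generated on $\Gbar$. Pull back the sections of $\Ical(c_4D)$ by $p^sQ$. By assumption, $p^sQ$ does not vanish along any curve through $x$. So the resulting linear system has a member $\Gamma'$ that contains none of the components of $\Gamma$ through $x$. By \eqref{eqn:tangency},
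\[
\Gamma'\sim c_4D_{mp^s}\qquad\text{and}\qquad\operatorname{mult}_x\Gamma'\ge p^s.
\]

\smallskip\noindent\textbf{Step 3: Their intersection.}
Let $\Gamma''$ be the part of $\Gamma'$ consisting of the components through $x$. It has no component in common with $\Gamma$, and $\Gamma$ is nef. Hence
\[
\tau jp^{r+s}\le\Gamma\cdot\Gamma''\le\Gamma\cdot\Gamma'\ll jN^2p^{2r},
\]
where the last estimate is Lemma~\ref{lem:intersections}(b). Thus $\tau\ll N$. But $g\ge2$, so the exponent in \eqref{eqn:tau} exceeds $1$, and we have a contradiction for large $N$. This completes the proof of Proposition~\ref{prop:torsioncurve}.
\end{proof}

\section{A One-Dimensional Subtorus at a Place of Bad Reduction}

We call an irreducible curve $T\subset S$ a \emph{torsion curve} if it meets $U$ and $P$ is torsion on $T\cap U$. By Proposition~\ref{prop:torsioncurve} the torsion curves cover $U(k)$, so there are infinitely many of them.

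\begin{lemma}\label{lem:exceptional}
Assume \eqref{eqn:standing}. After blowing up boundary points, there are a boundary component $E\cong\PP^1$ and a non-zero multiple $Q$ of $P$ with the following properties.
\begin{itemize}
\item[(a)] The restriction $\Gcal_E$ is a constant semiabelian scheme, and $Q$ is a section of $\Gcal$ at the generic point of $E$.
\item[(b)] The restriction $Q|_E$ is a non-constant rational map into a one-dimensional subtorus of the fiber.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\Sigma_m\subset S$ be the set of points at which $mP$ is not a section of $\Gcal$. Over a point of codimension one, $\Gcal$ is the identity component of the N\'eron model, so $\Sigma_m$ is finite for suitable $m$. Since $\Sigma_{mm'}\subset\Sigma_m$, there is a finite set $\Sigma$ of boundary points such that $\Sigma_m=\Sigma$ for all sufficiently divisible $m$.

We claim that some torsion curve meets $\Sigma$. The N\'eron--Severi group of $S$ has finite rank, so there is a non-trivial numerical relation among torsion curves. Numerically trivial classes over $\bar\FF_p$ are torsion. We therefore get two distinct, linearly equivalent, effective divisors $G$ and $G'$ supported on torsion curves. If these curves avoid $\Sigma$, then for all sufficiently divisible $n$ the map $nP$ is a section of $\Gcal$ near $G$ and vanishes on the support of $G$. Then $D_n\cdot G=D_0\cdot G$, and Lemma~\ref{lem:descent} contradicts \eqref{eqn:standing}. This proves the claim.

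So let $T$ be a torsion curve through a point $x\in\Sigma$, and let $Q=mP$, where $\Sigma_m=\Sigma$ and $Q$ vanishes on $T\cap U$. Blow up points over $\Sigma$ until $Q$ is a morphism to $\Gbar$. The fiber over $x$ is connected, and $Q$ takes the value $0\in\Gcal_x$ where this fiber meets the strict transform of $T$. If $Q$ were $0$ on the whole fiber, then $Q$ would be a section of $\Gcal$ at $x$. Hence there is a component $E\cong\PP^1$ of the fiber on which $Q$ is non-constant and takes the value $0$. A rational map from $\PP^1$ to an abelian variety is constant, so $Q|_E$ is a non-constant rational map
\[
\bar w:E\dashrightarrow\TT
\]
into the maximal torus $\TT$ of $\Gcal_x$. We now take as our model the stage of the sequence of blow-ups at which $E$ first appears. Then (a) holds, and $E$ meets the rest of the boundary in at most two points.

Let $y$ be any other point of $E$. Write its completed local ring as $k[[e,s]]$, with $E=\{e=0\}$. For $n\ge1$, the scheme $[\ell^n]^{-1}Q$ is finite \'etale over $k[[e,s]][1/e]$, and its monodromy group is an $\ell$-group because $A[\ell]\subset A(F)$. By Abhyankar's lemma \cite[XIII.5]{SGA1}, it splits completely after adjoining a root $e'$ of $e$. In particular, it splits over the fraction field of $k((s))[[e']]$. Since $[\ell^n]$ is \'etale on $\Gcal$, each $\ell^n$-th root of $\bar w$ is the reduction of a point of $[\ell^n]^{-1}Q$, and so lies in $\TT\bigl(k((s))\bigr)$. As $n$ is arbitrary, the coordinates of $\bar w$ have neither a zero nor a pole at $y$.

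Thus $\bar w$ is a non-constant morphism $\GG_m\to\TT$, which is to say a homomorphism followed by a translation. The translation is by a point of finite order, so a multiple of $Q$ satisfies (b).
\end{proof}

We keep this model. Choose an affine open set that meets $E$, avoids the other boundary components, on which $Q$ is a section of $\Gcal$, and on which $E$ has an equation $e=0$. Let $E^\circ$ be its intersection with $E$, and let $\Lambda$ be the $e$-adic completion of its coordinate ring. Homomorphisms from a torus to a smooth commutative group scheme lift uniquely over nilpotent thickenings \cite[IX.3.6]{SGA3}. So the subtorus in Lemma~\ref{lem:exceptional}(b) lifts to compatible closed immersions of group schemes
\[
\varphi:\GG_m\longrightarrow\Gcal\quad\text{over }\Lambda/e^i\Lambda,\quad i\ge1.
\]
By construction, $Q$ lies in the image of $\varphi$ modulo $e$. The torsion curves through the points of $E$ turn this congruence into an equality.

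\begin{proposition}\label{prop:subtorus}
After replacing $Q$ by $p^rQ$ for a suitable $r$, there is a unit $w\in\Lambda^*$ such that $Q=\varphi(w)$.
\end{proposition}
\begin{proof}
Let $\overline W\subset\Gcal$ be the closure of the set $W$ of non-zero $p$-torsion points of $\Gcal_U$. Its pull-back by the zero section is supported on the boundary, so it is a closed subscheme of an effective divisor $\partial$ supported on the boundary. It follows that if $R\in\Gcal\bigl(k[[t]]\bigr)$ has its generic point in $W$, then
\begin{equation}\label{eqn:ptorsion}
R\equiv0\pmod{t^i}\quad\Longrightarrow\quad i\le\ord_t\partial.
\end{equation}

Choose $w_0\in\Lambda^*$ with $Q\equiv\varphi(w_0)\pmod e$, and choose $r$ with $p^{r-1}>\ord_E\partial$. We replace $Q$ and $w_0$ by $p^rQ$ and $w_0^{p^r}$. Since $[p]^*\Ical\subset\Ical^p$, we then have
\begin{equation}\label{eqn:congruence}
Q\equiv\varphi(w_0)\pmod{e^{p^r}}.
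\end{equation}

Let $y\in E^\circ(k)$. By Proposition~\ref{prop:torsioncurve}, $Q$ is torsion along some curve through $y$. That curve is not $E$, since $Q|_E$ is non-constant, so it meets $U$. A branch of it at $y$ gives a homomorphism $\Lambda\to k[[t]]$ for which $\nu=\ord_te$ is finite and positive, and $\ord_t\partial=\nu\ord_E\partial$.

In $\Gcal\bigl(k[[t]]\bigr)$, write $Q=Q'+Q''$, where $Q'$ has order prime to $p$ and $Q''$ has $p$-power order. We have $Q(y)=\varphi(\zeta)$ for some $\zeta\in k^*$, which has order prime to $p$. Such torsion points lift uniquely, so $Q'=\varphi(\zeta)$.

Suppose that $Q''\ne0$, and let $R$ be a multiple of $Q''$ of order $p$. By \eqref{eqn:congruence} there is a unit $u$ with $R\equiv\varphi(u)\pmod{t^{\nu p^r}}$. From $pR=0$ we get $u^p\equiv1\pmod{t^{\nu p^r}}$. Hence $u\equiv1$ and $R\equiv0$ modulo $t^{\nu p^{r-1}}$. This contradicts \eqref{eqn:ptorsion}. Therefore $Q=\varphi(\zeta)$ on the branch.

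Let $\mathfrak a\subset\Lambda$ be the ideal of the formal subscheme on which $Q$ factors through $\varphi$. We have shown that for every $y\in E^\circ(k)$, the ideal $\mathfrak a$ vanishes on a branch through $y$ on which $e\ne0$. A non-zero element of $\Lambda$ has the form $e^if$ with $f(y)\ne0$ for some $y\in E^\circ(k)$, so it cannot lie in $\mathfrak a$. Thus $\mathfrak a=0$, which completes the proof of Proposition~\ref{prop:subtorus}.
\end{proof}

\section{A Determinant Bound via Fourier Expansion}

Let $F_E$ be the completion of $F$ at $\ord_E$. We recall Raynaud's uniformization over $F_E$; see \cite{BL} and \cite[\S4]{Gubler}. There are an extension $\widetilde G$ of an abelian scheme by the split torus $\TT$, having the same formal completion as $\Gcal$, and a surjective analytic homomorphism $\widetilde G^{\mathrm{an}}\to A^{\mathrm{an}}$. The pull-back of $\Lcal$ to $\widetilde G^{\mathrm{an}}$ comes from the abelian quotient. The canonical metric is the model metric multiplied by $\exp(-q)$, where $q$ is a quadratic function of the toric valuations, with $q(0)=0$ and positive definite quadratic part.

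Consequently $\varphi$ extends to an analytic homomorphism $\varphi:\GG_m^{\mathrm{an}}\to A^{\mathrm{an}}$, and $\varphi^*\Lcal$ has a nowhere vanishing section $\varepsilon$ satisfying
\begin{equation}\label{eqn:quadratic}
-\log\|\varepsilon(z)\|_v=\alpha\,v(z)^2+\beta\,v(z).
\end{equation}
Here $v$ is any valuation extending $\ord_E$, and $\alpha>0$ and $\beta$ are constants.

\begin{proposition}\label{prop:fourier}
Let $L/F$ be a field that is complete for a valuation $v$ with $v|_F=e_v\ord_E$, where $e_v>0$. Let $\sigma_1,\ldots,\sigma_R\in H^0(A_L,\Lcal^{\otimes d})$, let $n_1,\ldots,n_R\in\ZZ$, and let $Q$ be as in Proposition~\ref{prop:subtorus}. Then $\Delta=\det\bigl(\sigma_i(n_lQ)\bigr)_{1\le i,l\le R}$ satisfies
\[
\log\|\Delta\|_v\le\sum_{i=1}^R\log\|\sigma_i\|_v-e_v\,\frac{R(R^2-1)}{48\,\alpha d}.
\]
\end{proposition}
\begin{proof}
Both sides scale with $v$, so we may assume that $e_v=1$. Each $\sigma_i$ has a Fourier expansion
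\[
\sigma_i\bigl(\varphi(z)\bigr)=\Bigl(\sum_{j\in\ZZ}a_{ij}z^j\Bigr)\varepsilon(z)^d
\]
that converges on all of $\GG_m^{\mathrm{an}}$. The maximum principle on the circle $v(z)=\rho$, together with \eqref{eqn:quadratic}, gives
\[
v(a_{ij})+j\rho+d(\alpha\rho^2+\beta\rho)\ge-\log\|\sigma_i\|_v\quad\text{for all $\rho\in\QQ$.}
\]
Taking the infimum over $\rho$ yields
\begin{equation}\label{eqn:decay}
v(a_{ij})\ge\frac{(j+d\beta)^2}{4\alpha d}-\log\|\sigma_i\|_v.
\end{equation}

Proposition~\ref{prop:subtorus} gives $n_lQ=\varphi(w^{n_l})$ with $v(w)=0$, and $\varepsilon$ has norm $1$ at these points. In this trivialization,
\[
\Delta=\sum_{j_1,\ldots,j_R}a_{1j_1}\cdots a_{Rj_R}\det\bigl(w^{n_lj_i}\bigr)_{i,l}.
\]
The inner determinants have non-negative valuation, and they vanish unless $j_1,\ldots,j_R$ are distinct. For distinct integers $j_i$ and any real number $\gamma$, we have $\sum_i(j_i+\gamma)^2\ge R(R^2-1)/12$. The proposition now follows from \eqref{eqn:decay}.
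\end{proof}

\section{A Height Lower Bound for Specializations}

\begin{theorem}\label{thm:surface}
Let $S$ be an integral projective surface over $\bar\FF_p$, and let $H$ be an ample divisor on $S$. Consider an abelian scheme of relative dimension $g\ge2$ over a dense open set $U\subset S$, with generic fiber $A$, and a section $P$ whose multiples are Zariski dense. Assume that $(A,P)$ does not descend. Then there is a constant $c>0$ such that
\[
\hhat_T(P)\ge c\,(H\cdot T)
\]
for all but finitely many irreducible curves $T\subset S$ that meet $U$.
\end{theorem}

\begin{proof}
If the conclusion fails, then \eqref{eqn:standing} holds on a model that dominates $S$. We pass to the model of Lemma~\ref{lem:exceptional}, and we take $E$ and $Q=mP$ as in Proposition~\ref{prop:subtorus}. Let $M$ be a large integer prime to $p$, and put
\[
R=M^{2g}\qquad\text{and}\qquad n=MR.
\]
Implied constants are independent of $M$.

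\smallskip\noindent\textbf{Step 1: A test curve.}
Blow up $S$ so that $nQ$ is a morphism to $\Gbar$, and let $Y$ be the inverse image of the generic member of $|D|$. Thus $Y$ is the generic fiber, over the projective space $|D|$, of an incidence variety that is a projective bundle over the surface. So $Y$ is a test curve that dominates $S$ and passes through no $k$-point of the surface. Lemmas~\ref{lem:ST}(a) and~\ref{lem:intersections}(b) give
\begin{equation}\label{eqn:Yheights}
\begin{aligned}
\deg_YH&=H\cdot D_{mn}\ll n^2,\\
\hhat_Y(P)&=\lim_{a\to\infty}a^{-2}(D_a\cdot D_{mn})\ll1.
\end{aligned}
\end{equation}

Each point of $Y$ on $E$ lies over the generic point of $E$. The associated place $v$ therefore restricts to a positive multiple $e_v\ord_E$ on $F$, and we write $v\mid E$. The map $nQ|_E$ onto the closure of a one-dimensional torus has degree at least $n$, so
\begin{equation}\label{eqn:weight}
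\sum_{v\mid E}e_v=D_{mn}\cdot E\ge n.
\end{equation}

\smallskip\noindent\textbf{Step 2: Torsion translates of a theta function.}
Since $p\nmid M$, over $\Fbar$ we have the decomposition under the characters of $A[M]$,
\[
H^0\bigl(A,\Lcal^{\otimes M^2}\bigr)=H^0\bigl(A,[M]^*\Lcal\bigr)=\bigoplus_{\eta\in A^\vee[M]}[M]^*H^0(A,\Lcal\otimes\eta).
\]
Each $\Lcal\otimes\eta$ is the translate of $\Lcal$ by a torsion point $\xi$. We translate the section $\theta$ of Lemma~\ref{lem:ST} by $\xi$ and pull it back by $[M]$. This gives $R$ linearly independent sections $\sigma_1,\ldots,\sigma_R$ of $\Lcal^{\otimes M^2}$.

We work over a finite extension of the function field of $Y$ over which these sections are defined. Translation and pull-back preserve canonical metrics up to a constant at each place. The logarithms of these constants sum to $0$, because $\xi$ has canonical height $0$. So Lemma~\ref{lem:ST}(b) and \eqref{eqn:Yheights} give
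\begin{equation}\label{eqn:sigmaheights}
\sum_v\log\|\sigma_i\|_v=\sum_v\log\|\theta\|_v\le O(n^2).
\end{equation}

\smallskip\noindent\textbf{Step 3: The product formula.}
By Lemma~\ref{lem:zero} below, evaluation at the first $O(R)$ multiples of $Q$ is injective on $H^0(A,\Lcal^{\otimes M^2})$. So there are integers $0\le n_1,\ldots,n_R\ll R$ such that
\[
\Delta=\det\bigl(\sigma_i(n_lQ)\bigr)\ne0.
\]
This determinant lies in the tensor product of the fibers of $\Lcal^{\otimes M^2}$ at the points $n_lQ$. The product formula and \eqref{eqn:Yheights} give
\begin{equation}\label{eqn:lower}
-\sum_v\log\|\Delta\|_v=M^2\sum_{l=1}^Rn_l^2\,\hhat_Y(Q)\ll M^2R^3.
\end{equation}
At every place we have $\|\Delta\|_v\le\prod_i\|\sigma_i\|_v$, and at the places $v\mid E$ we have the sharper bound of Proposition~\ref{prop:fourier}. Adding these, and using \eqref{eqn:weight} and \eqref{eqn:sigmaheights}, we find that
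\begin{equation}\label{eqn:upper}
-\sum_v\log\|\Delta\|_v\ge\frac{nR(R^2-1)}{48\,\alpha M^2}-O(Rn^2).
\end{equation}
Since $n=MR$, the estimates \eqref{eqn:lower} and \eqref{eqn:upper} imply that $R^4/M\ll M^2R^3$. In other words,
\[
M^{2g}\ll M^3.
\]
This is false for large $M$, because $g\ge2$. So \eqref{eqn:standing} is impossible, which completes the proof of Theorem~\ref{thm:surface}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly (c) implies (b). If $(\Acal,P)$ comes from a finite field, then infinitely many points of $C'$ lie over $C_1(\bar\FF_p)$, and $P$ is torsion at each of them. So (b) implies (a).

Assume (a). After a finite extension of $K$, all of the data are defined over $K$. Let $B/k$ be the smooth projective curve with function field $Kk$, and let $F$ be the function field of $C$ over $Kk$. Choose a smooth projective surface $S\to B$ with function field $F$, and spread out $\Acal$ and $P$ over an open set $U\subset S$. Let $\Phi$ be the class of a fiber of $S\to B$.

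All but finitely many $t\in C(\Kbar)$ determine a horizontal curve $T\subset S$ that meets $U$, and each curve arises from only finitely many $t$. Up to a fixed normalizing factor,
\[
\hhat\bigl(P(t)\bigr)=\frac{\hhat_T(P)}{\Phi\cdot T}\gg\frac{\hhat_T(P)}{H\cdot T}.
\]
So if $(A,P)$ does not descend, then (c) follows from Theorem~\ref{thm:surface}.

Suppose instead that $(A,P)$ descends to $k_1\subset\Fbar$, say $mP=\psi(P_1)$ with $\psi:A_1\to A$ an isogeny. The pair $(A_1,P_1)$ is defined over the function field of a curve $C_1/k$, and the inclusion $k(C_1)\subset\Fbar$ gives a map from a cover $C'$ of an open subset of $C$ to $C_1\otimes\Kbar$. By (a) this map is constant, which means that $k_1=\Kbar$. Then for all but finitely many $t$, the height of $mP(t)$ equals the canonical height of the fixed point $P_1\in A_1(\Kbar)$ relative to $\psi^*\Lcal$. That height is positive, since $P_1$ is non-torsion and $K$ is a global field. So (c) holds in this case as well.
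\end{proof}

It remains to prove the zero estimate. It is a special case of the results in \cite{MW}, and we include the argument to show that it does not depend on the characteristic.

\begin{lemma}\label{lem:zero}
Let $Q\in A(\Fbar)$ have Zariski dense multiples, let $d\ge1$, and put $N=d^g(\Lcal^g)$. A section $\sigma\in H^0(A_{\Fbar},\Lcal^{\otimes d})$ that vanishes at $nQ$ for all $0\le n\le gN$ is zero.
\end{lemma}
\begin{proof}
Suppose that $\sigma\ne0$. For $0\le j\le g$, let
\[
X_j=\bigl\{x\in A:\sigma(x+nQ)=0\text{ for all }0\le n\le jN\bigr\}.
\]
These $g+1$ closed sets are decreasing, contain $0$, and have dimension less than $g$. So $\dim X_j=\dim X_{j+1}$ for some $j$. Let $V$ be a component of $X_{j+1}$ of maximal dimension. Then $V+nQ$ is a component of $X_j$ for each $0\le n\le N$. These translates are distinct, since otherwise $V$ would be stable under a non-zero multiple of $Q$, and so would equal $A$.

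On the other hand, $X_j$ is an intersection of divisors that are numerically equivalent to $\Lcal^{\otimes d}$. Intersecting a closed set with such a divisor does not increase the sum of $d^{\dim Z}\deg_\Lcal Z$ over its components $Z$. Hence $X_j$ has at most $N$ components, a contradiction.
\end{proof}

\appendix

\section{Verification of the height comparison}\label{app:ST}

\begin{proof}[Proof of Lemma~\ref{lem:ST}]
The divisor $D-\pi^*D_0$ on $\Gbar$ extends $\Lcal$, so it defines a model metric $\|\cdot\|'_v$ at each place $v$ of a test curve $Y$. Consider the closure of the graph of $[2]$ in $\Gbar\times_S\Gbar$. On it, the isomorphism $[2]^*\Lcal\cong\Lcal^{\otimes4}$ and its inverse are regular over $U$. Their poles are therefore bounded by $\pi^*Z$ for some effective divisor $Z$ supported on the boundary. Tate's telescoping sum then gives
\[
\Bigl|\log\bigl(\|\cdot\|_v/\|\cdot\|'_v\bigr)\Bigr|\le\Bigl(\frac14+\frac1{16}+\cdots\Bigr)\ord_vZ=\frac13\ord_vZ.
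\]
Since $H$ is ample, the numbers $\deg_YZ$ and $|\deg_YD_0|$ are at most a fixed multiple of $\deg_YH$. Summing over $v$ at the point $nP$ proves (a).

For (b), let $\theta$ be the restriction to $A$ of a non-zero global section of $\Ocal(D)$, divided by the pull-back of a non-zero rational section $s_0$ of $\Ocal(D_0)$. Then $\log\|\theta\|'_v\le\ord_v(s_0)$ at every place. Hence
\[
\sum_v\log\|\theta\|_v\le\deg_YD_0+\tfrac13\deg_YZ\ll\deg_YH.\qedhere
\]
\end{proof}

\end{document}
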